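\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{coroll}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{claimproof}{\begin{proof}[Proof of Claim]}{\end{proof}}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Dol}{\mathrm{Dol}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
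\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\Fr}{\mathsf{F}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\hY}{\widehat{Y}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\re}{Re}

\title[Cohomology jump loci of arbitrary rank]{Cohomology jump loci of arbitrary rank\\ on projective varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fix a smooth complex projective variety $X$ and a rank $r$. We show that finitely many products $T\times Q_1\times\dots\times Q_k$, with $T$ an algebraic torus and the $Q_i$ irreducible symplectic factors, account for all rank $r$ cohomology jump loci on $X$, simultaneously for all twists by variations of Hodge structure. Each irreducible component is the finite image of a translated subtorus times some of the factors times a point. The same holds for every $\CC^*$-stable subvariety of the character variety. We deduce a geometric Andr\'e--Oort theorem for character varieties. We also deduce that the positive-dimensional proper jump loci in the $\SL_r$ character variety of a curve of genus at least three all lie in one proper Zariski closed subset.
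\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $X$ be a connected smooth projective variety over $\CC$, and let
\[M_B(X,r)=\Hom(\pi_1(X),\GL_r)/\!/\GL_r\]
be its character variety, whose points are the semisimple local systems of rank $r$. Take a morphism $g\colon X'\to X$ of smooth projective varieties, a polarizable complex variation of Hodge structure $\mathbb F$ on $X'$, and an algebraic representation $\varrho$ of $\GL_r$. These define the \emph{twisted cohomology jump loci}
\[\Sigma^i_k(g,\mathbb F,\varrho)=\big\{\mathbb V\in M_B(X,r)\ \big|\ \dim H^i(X',\mathbb F\otimes g^*\varrho(\mathbb V))\geq k\big\}.\]
The usual jump loci correspond to $g=\mathrm{id}$, $\mathbb F=\CC$ and the standard representation. As the data vary, one obtains infinitely many subvarieties of the same space.

In rank one, the theorems of Green--Lazarsfeld \cite{GL91} and Simpson \cite{Sim93} describe all of them at once. The character variety is a finite union of tori, and every jump component is a translated subtorus. Simpson placed this result in a theory of absolute subsets, which Budur--Wang \cite{BW20} extended to all smooth varieties. They proposed that absolute subsets in higher rank behave like the special subvarieties in the Manin--Mumford and Andr\'e--Oort conjectures.

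In higher rank the local structure of jump loci is governed by deformation theory \cite{BW15}, but much less is known globally. Tran \cite{Tra26} recently treated the untwisted loci in rank two. Up to normalization and finite quotients, their components are products of a torus with a character variety of a Deligne--Mumford curve. The proof rests on the rank two classification of Corlette--Simpson \cite{CS08}.

We prove a structure theorem in every rank which, as in rank one, is uniform in the twist. Recall that $\CC^*$ acts continuously on $M_B(X,r)$ by scaling Higgs fields.

\begin{definition}
A \emph{special subvariety} of $M_B(X,r)$ is an irreducible Zariski closed subset which is stable under the unit circle $S^1\subset\CC^*$.
\end{definition}

Such a subvariety is automatically $\CC^*$-stable. The components of twisted jump loci are special, as are those of Simpson's absolute closed subsets and of the Hodge subvarieties of \cite{BBT24} used in \cite{Tra26}. The special points are the complex variations of Hodge structure.

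\begin{theorem}\label{thm:main}
For given $X$ and $r$ there are finitely many finite morphisms
\[\Phi_j\colon T_j\times Q_{j,1}\times\dots\times Q_{j,k_j}\longrightarrow M_B(X,r)\]
with the following properties.
\begin{enumerate}
\item $T_j$ is an algebraic torus. Each $Q_{j,i}$ is a normal affine variety with simply connected smooth locus, and a dense open subset of it carries a hyperk\"ahler metric with irreducible holonomy.
\item Every special subvariety of $M_B(X,r)$ is equal to
\[\Phi_j\Big(S\times\prod_{i\in\cI}Q_{j,i}\times\{p\}\Big)\]
for some $j$, some translated subtorus $S\subseteq T_j$, some $\cI\subseteq\{1,\dots,k_j\}$ and some point $p\in\prod_{i\notin\cI}Q_{j,i}$.
\end{enumerate}
\end{theorem}

\begin{coroll}\label{cor:jump}
Every irreducible component $Z$ of a twisted jump locus has the form in Theorem \ref{thm:main}. Its normalization is
\[Z^\nu\simeq(T\times Q)/H,\]
where $T$ is a torus, $H$ is a finite group, and $Q$ has simply connected smooth locus and belongs to a finite list depending only on $X$ and $r$.
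\end{coroll}

The next statement is the positive-dimensional, or geometric, Andr\'e--Oort property for character varieties.

\begin{coroll}\label{cor:AO}
Let $W\subseteq M_B(X,r)$ be an irreducible closed subvariety in which the positive-dimensional special subvarieties are Zariski dense. Then $W=\Phi_j(F\times W')$ for some $j$, where $F$ is a positive-dimensional subtorus of $T_j$ or one of the $Q_{j,i}$, and $W'$ is a subvariety of a complementary factor.
\end{coroll}

When there is no torus and only one factor, the special subvarieties cannot be dense.

\begin{coroll}\label{cor:curve}
Let $C$ be a smooth projective curve of genus at least $3$, and let $r\geq2$. All proper positive-dimensional special subvarieties of $M_B(C,\SL_r)$ lie in finitely many proper special subvarieties. Suppose that $\mathbb V$ lies outside these and does not underlie a variation of Hodge structure. Then every number $\dim H^i(X',\mathbb F\otimes g^*\varrho(\mathbb V))$ equals its generic value on $M_B(C,\SL_r)$.
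\end{coroll}

\begin{remark}
We do not identify the factors $Q_{j,i}$, and the finiteness is not effective. Lam \cite{Lam26} has proposed unexpected examples of such subvarieties for punctured curves already in rank two. We also make no claim about the arithmetic nature of the translates $S$ or of the points $p$.
\end{remark}

\subsection{Maximum principles on special subvarieties}
After restriction to a curve, a special subvariety is a totally geodesic hyperk\"ahler subvariety for Hitchin's metric. It is noncompact, usually singular, and may lie over the discriminant of the Hitchin map. We use no asymptotic description of the metric. The basic observation is this: if a function is subharmonic along quaternionic lines, then its maximum on Hitchin fibers is plurisubharmonic on the Hitchin base.

This gives a Liouville theorem (Lemma \ref{lem:liouville}), and from it a decomposition of Beauville--Bogomolov type for each special subvariety (Theorem \ref{thm:product}). A version with a complex parameter shows that real analytic families of hyperk\"ahler subvarieties can be complexified (Proposition \ref{prop:hartogs}).

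\subsection{Outline of the finiteness argument}
Call a special subvariety $Y$ of a special subvariety $Z$ \emph{split} if it is locally a Riemannian factor of $Z$ (Definition \ref{def:split}). The split subvarieties are the ones listed in Theorem \ref{thm:main}. By induction on the dimension, it suffices to show that $Z$ has only finitely many maximal nonsplit special subvarieties (Theorem \ref{thm:finite}).

In Section \ref{sec:families} we show that a maximal nonsplit subvariety cannot be deformed. A deformation would complexify and sweep out a larger special subvariety, of which the original one is a factor.

In Section \ref{sec:finite} we show that any infinite set of special subvarieties has a member which can be deformed. The Zariski closure of their frame bundles, for a suitable Noetherian topology, is foliated by hyperk\"ahler submanifolds. Its leaves need not be closed, as irrational subspaces in a torus show. We find closed deformations by studying the holonomy of the foliation and using that Hitchin fibers are isotropic.

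\subsection{Sources of the method}
In a compact hyperk\"ahler manifold, Verbitsky \cite{Ver98} showed that deformations of hyperk\"ahler subvarieties are parallel. Section \ref{sec:families} is a noncompact counterpart of his results. The passage from infinitely many totally geodesic submanifolds to an analytic family is used by Filip--Fisher--Lowe \cite{FFL24}. The finiteness theorems of \cite{EFW18,BKU24} are models for our statement. For quaternionic plurisubharmonic functions see \cite{AV06}. Proposition \ref{prop:hartogs} is modeled on the classical theorems of Hartogs and Lelong on plurisubharmonic functions depending on a parameter.

\section{Preliminaries}

For the theorems of Rad\'o, Remmert, Remmert--Stein and Bishop see \cite{Chi89}, and for subanalytic sets see \cite{BM88}. Dimensions and codimensions are complex unless stated otherwise.

\subsection{Hitchin's metric}
Fix a smooth projective curve $C$ of genus at least $2$. Throughout, $M$ denotes a finite product of moduli spaces of semisimple local systems on $C$, of arbitrary ranks. The open set $M^s\subseteq M$ is where all of these local systems are irreducible. Special subvarieties of $M$ are defined as before. We use the following standard facts \cite{Hit87,HKLR87,Sim92,Sim94,Sim97}.

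\begin{description}
\item[(M1)] The space $M$ underlies an affine variety $M_B$ and a quasi-projective variety $M_{\Dol}$. The manifold $M^s$ is hyperk\"ahler, with complex structures $I$ (Dolbeault), $J$ (Betti) and $K=IJ$. The forms $\Omega_I=\omega_J+i\omega_K$ and $\Omega_J=\omega_K+i\omega_I$ are algebraic. The group $\CC^*$ acts algebraically on $M_{\Dol}$, with weight one on $\Omega_I$. The Hitchin map $h=(h_j)$ is projective, and $h_j$ has weight $d_j>0$.

\item[(M2)] The energy $E=\frac12\|\theta\|^2$ is continuous and proper on $M$. On $M^s$ its gradient $\nabla E$ generates $\RR_{>0}$, and $\xi=I\nabla E$ generates $S^1$. The circle acts by isometries which preserve $I$ and rotate $J,K$. We have $|\nabla E|^2\leq2E$, and $\nabla\xi-\frac12I$ is $\HH$-linear.

\item[(M3)] Let $\tau(y,\lambda)\in M_B$ be the monodromy of $\nabla_{\mathrm{unitary}}+\lambda^{-1}\theta+\lambda\theta^*$ for the harmonic bundle $y$. The map $\tau\colon M\times\CC^*\to M_B$ is continuous. On $M^s\times\CC^*$ it is holomorphic for the twistor complex structure. Each $\tau(\cdot,\lambda)$ is a diffeomorphism of $M^s$ and preserves $M\setminus M^s$. For $|\lambda|=1$ we have $\tau(y,\lambda)=\lambda^{-1}\cdot y$.

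\item[(M4)] The space $M$ is covered by the sets $\sigma(M'^s)$ for finitely many direct sum maps $\sigma\colon M'\to M$, where $M'$ is a product of the same kind. Each $\sigma$ is equivariant and finite in both algebraic structures, and $h\circ\sigma$ factors through the Hitchin map of $M'$.
\end{description}

For a function $u$ on a hyperk\"ahler manifold, put
\[\cL u(v)=\Hess u(v,v)+\Hess u(Jv,Jv),\qquad \cQ u(v)=\cL u(v)+\cL u(Iv).\]
Thus $\cL$ is the Levi form for $J$, and $\cQ$ is the trace of the Hessian on the quaternionic line $\HH v$. The definition of $\cQ$ is symmetric in $I,J,K$. Hence $\cQ u\geq0$ if $u$ is $J$-plurisubharmonic, and $\cQ u=0$ if $u$ is the real part of an $I$-holomorphic function. By (M2),
\begin{equation}\label{eq:potential}
\cL E(v)=|v|^2 .
\end{equation}

Fix a closed embedding $x\colon M_B\to\CC^N$.

\begin{lemma}\label{lem:estimates}
There is a constant $c$ such that $|h_j|\leq cE^{d_j/2}$ and $|dh_j|\leq cE^{(d_j-1)/2}$, and
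\[\log(2+|x(\tau(y,\lambda))|)\leq c(|\lambda|+|\lambda|^{-1})(1+E(y)^{1/2}),\qquad E^{1/2}\leq c\log(2+|x|).\]
\end{lemma}

\begin{proof}
The Bochner inequality $\Delta|\theta|^2\geq-c|\theta|^2$ on $C$ gives $\sup|\theta|^2\leq cE$. The first two bounds follow, since $h$ is built from the $\operatorname{tr}\theta^d$. The third follows by integrating the connection along fixed loops.

For the last bound, consider the least norm of the images of a fixed symmetric generating set of $\pi_1(C)$, among the semisimple representations over a point of $M_B$. This function is semialgebraic, and locally bounded by the Kempf--Ness theorem. So it is bounded by a power of $2+|x|$. Geodesic coning over a triangulation of $C$ then gives an equivariant map to the symmetric space with Lipschitz constant $O(\log(2+|x|))$. The harmonic map has no larger energy.
\end{proof}

Let $V$ be a normal variety finite over $M_B$. Write $\cO_c(V)$ for the space of holomorphic functions on $V$ which are $O(\exp(cE^{1/2}))$. By the lemma, this is a finite-dimensional space of regular functions, and every regular function lies in some $\cO_c(V)$.

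\begin{lemma}\label{lem:isotropic}
If $V\subseteq M_{\Dol}$ is an irreducible subvariety meeting $M^s$, then $\Omega_I$ extends holomorphically to any resolution of $V$. Moreover, $\Omega_I$ pulls back to zero under every smooth map to $M^s$ whose image lies in one fiber of $h$.
\end{lemma}

\begin{proof}
The variety $M_{\Dol}$ has symplectic singularities \cite{Tir19}, so it is klt. Regular forms on the smooth locus of a klt variety pull back to regular forms on smooth varieties \cite{Keb13}. This applies to $\Omega_I$ and to its contraction $\alpha$ with the holomorphic generator of $\CC^*$. Note that $d\alpha=\Omega_I$. If $V$ is compact, then $\alpha$ is closed on the resolution, so $\Omega_I$ vanishes there. For the last assertion, stratify the fiber by smooth subvarieties. On a dense open set, the given map takes its values locally in one stratum.
\end{proof}

\subsection{Analytic functions near the reducible locus}
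Let $\Fr\to M^s$ be the bundle of $\HH$-linear isometries $e\colon\HH^m\to T_yM^s$. It is parallelized by the standard horizontal fields $X_u$, for $u\in\HH^m$, and the vertical fields from $\mathfrak{sp}(m)$.

Let $\cR$ be the smallest algebra of real functions on $\Fr$ which is stable under these fields and contains the constants, $E$, and the real and imaginary parts of $x$ and $h$. Its elements are real analytic. The functions $x$ and $X_ux$ immerse $\Fr$ in a Euclidean space. Linear dependence among the fields above and their brackets is therefore expressed by the vanishing of elements of $\cR$.

\begin{lemma}\label{lem:tame}
Let $R>0$.
\begin{enumerate}
\item The zero sets of subsets of $\cR$ in $\Fr\cap\{E\leq R\}$ satisfy the descending chain condition. The difference of two of them has finitely many connected components.
\item The graph of $E$ is subanalytic in $\CC^N\times\RR$.
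\end{enumerate}
\end{lemma}

\begin{proof}
Consider the affine Hilbert space of pairs $a$ consisting of a unitary connection and a Higgs field, of class $W^{2,2}$, with its flat $L^2$ hyperk\"ahler structure. Let $D_a$ be the infinitesimal gauge action, restricted to the orthogonal complement of the central constants. A solution $a$ of Hitchin's equations lies over $M^s$ exactly when $D_a^*D_a$ is invertible. The tangent space of $M^s$ is then the image of
\[\Pi_a=1-\sum_{L\in\{1,I,J,K\}}L\,D_a(D_a^*D_a)^{-1}D_a^*\,L^{-1},\]
and $X_u$ lifts to the field $(a,e)\mapsto\big(e(u),(d_{e(u)}\Pi)\circ e\big)$.

Let $a_0$ be any solution, possibly reducible. The operators $D_a^*D_a$ form an analytic Fredholm family of index zero. So near $a_0$ there is an analytic function $\delta$, vanishing exactly where $D_a^*D_a$ is not invertible, such that $\delta\Pi$ is analytic. The functions $E$, $h$ and $x$ are restrictions of analytic functions of $a$. Hence every element of $\cR$ has the form $F(a,e)/\delta(a)^k$. Here $F$ is polynomial in $e$ and analytic in $a$, on a neighborhood of $a_0$ independent of the element.

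By Lyapunov--Schmidt reduction, the solutions near $a_0$ in Coulomb gauge form a finite-dimensional real analytic set. So do the pairs $(a,e)$, with $e$ an orthonormal frame in the kernel of the linearized equations at $a$. As $\{E\leq R\}$ is compact in $M$, it is the image of finitely many compact semianalytic sets of solutions. This proves (2).

Likewise, $\Fr\cap\{E\leq R\}$ is the continuous image of finitely many sets $W\setminus\{\delta=0\}$, with $W$ compact semianalytic and all numerators $F$ analytic on a fixed neighborhood of $W$. Decreasing families of zero sets of analytic functions are locally stationary, and bounded semianalytic sets have finitely many components. This proves (1).
\end{proof}

\subsection{Quaternionic maps}
A submanifold of a hyperk\"ahler manifold with $\HH$-stable tangent spaces is totally geodesic \cite{Gra69}. Applied to graphs, this shows that maps with $\HH$-linear differential are totally geodesic.

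\begin{definition}
Let $U$ be a connected hyperk\"ahler manifold. A continuous map $\varphi\colon U\to M$ is \emph{quaternionic} if $\varphi^{-1}(M^s)$ is nonempty and $\varphi$ is smooth there with $\HH$-linear differential. It is \emph{isometric} if this differential preserves lengths.
\end{definition}

\begin{lemma}\label{lem:extension}
\leavevmode
\begin{enumerate}
\item A quaternionic map $\varphi$ is holomorphic from $(U,J)$ to $M_B$. If $\Sigma\subset M_B$ is Zariski closed, is $S^1$-stable and does not contain $\varphi(U)$, then $\varphi^{-1}(\Sigma)$ has codimension at least $2$.
\item If $U$ is simply connected, every germ of a quaternionic map on $U$ extends to a quaternionic map $U\to M$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $F$ be a regular function on $M_B$ which vanishes on $M\setminus M^s$ but not on $\varphi(U)$. The function $F(\tau(\varphi(y),\lambda))$ is continuous on $U\times\CC^*$, and holomorphic for the twistor structure away from its zeros. By Rad\'o's theorem it is holomorphic. Riemann's extension theorem then shows that $\tau(\varphi(y),\lambda)$ is holomorphic. Taking $\lambda=1$ and $\lambda=i$, we find that $\varphi^{-1}(\Sigma)$ is analytic for both $J$ and $K$. Its components therefore have even dimension.

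(2) Suppose that $\varphi$ is defined on one side of a smooth real hypersurface $\{\rho=0\}$. We compute the Levi form of $\{\rho=0\}\times\CC^*$ in twistor space. It is the restriction of $d(d\rho\circ I_\lambda)$ to the complex tangent space, where $I_\lambda$ is the complex structure over $\lambda$.

The $\lambda$-direction is isotropic. Its pairing with a vector $v$ tangent to $U$ is $d\rho(\dot I_\lambda v)$. Since $\dot I_\lambda$ is a multiple of a complex structure anticommuting with $I_\lambda$, the vector $v=\dot I_\lambda^{-1}\nabla\rho$ lies in the complex tangent space. Its pairing with the $\lambda$-direction is nonzero. So the Levi form is indefinite.

By Levi's extension theorem \cite[\S2.6]{Hor90}, the functions $x(\tau(\varphi(y),\lambda))$ extend locally across the hypersurface. At $\lambda=1$ this extends $\varphi$ as a holomorphic map to $M_B$, and the extension is quaternionic by analytic continuation. By enlarging concentric coordinate balls, we can now continue a germ along every path. The monodromy theorem finishes the proof.
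\end{proof}

\section{Geometry of special subvarieties}

\subsection{Algebraicity and the Hitchin fibration}
For an irreducible analytic subset $Y\subseteq M_B$ meeting $M^s$, write $Y^\circ$ for the smooth locus of $Y\cap M^s$.

\begin{prop}\label{prop:algebraic}
Let $\Sigma$ be an $S^1$-stable closed analytic subset of $M_B$. Then $\Sigma$ is $\CC^*$-stable and algebraic in both $M_B$ and $M_{\Dol}$. Its irreducible components are special and have even dimension. If a component $Y$ meets $M^s$, then $Y^\circ$ has $\HH$-stable tangent spaces, $Y\setminus Y^\circ$ has codimension at least $2$, and $\tau(Y^\circ,\lambda)=Y^\circ$ for every $\lambda$.
\end{prop}

\begin{proof}
We argue by induction on $\dim\Sigma$, for all $M$ at once. The circle acts on $M^s$ by diffeomorphisms. So it preserves the smooth locus of $\Sigma\cap M^s$ and each of its connected components. Let $Y$ be a component of $\Sigma$ meeting $M^s$. Then $Y^\circ$ is $J$-complex and $S^1$-stable, hence $K$-complex, hence $I$-complex. Write $\dim Y=2n$. The induction hypothesis applies to $Y\setminus Y^\circ$, so $Y$ is analytic in $M_{\Dol}$ by Remmert--Stein.

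By (M4), any other component is the finite image of a component of some $\sigma^{-1}(\Sigma)$ meeting $M'^s$. Thus $\Sigma$ is analytic in $M_{\Dol}$, and so is $\CC^*$-stable. Both $h^{-1}(0)$ and $(M_{\Dol}\setminus h^{-1}(0))/\CC^*$ are projective \cite{dC21}. By Chow's theorem, $\Sigma$ is algebraic in $M_{\Dol}$.

Next we show that $Y$ as above is algebraic in $M_B$. On a resolution of the Betti space $Y$, the function $E$ is a continuous plurisubharmonic exhaustion. By \eqref{eq:potential}, $(dd^cE)^{2n}$ is a multiple of the Riemannian volume of $Y^\circ$. In particular, compact sets have finite volume. This volume is also a multiple of $|\Omega_I^n|^2$, which $t\in\RR_{>0}$ scales by $t^{2n}$. By Lemma \ref{lem:estimates}, the set $\{E<R\}$ lies in the image of a fixed compact set under $t=R^{1/2}$. Hence $\vol(Y\cap\{E<R\})=O(R^n)$.

For $R\geq1$, the function $w=\log(1+|x|^2)$ is at most $cR^{1/2}$ on $\{E\leq R\}$. Put $w_R=cR^{-1/2}(3E-R)$. Then $\max(w,w_R)$ equals $w$ on $\{E<R/3\}$ and equals $w_R$ near $\{E=R\}$. By Stokes' theorem,
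\[\int_{Y\cap\{E<R/3\}}(dd^cw)^{2n}\leq\int_{Y\cap\{E<R\}}(dd^cw_R)^{2n}=O(1).\]
So $Y$ has finite Fubini--Study volume, and it is algebraic by the theorems of Bishop and Chow.

Finally, for $y\in Y\cap M^s$ the holomorphic curve $\tau(y,\cdot)$ lies in $Y$, because it does so on the unit circle. By induction, $\tau(\cdot,\lambda)$ maps $(Y\setminus Y^\circ)\cap M^s$ onto itself. It therefore maps the connected manifold $Y^\circ$ into itself, with open and closed image.
\end{proof}

For the rest of this section, $Y$ is a special subvariety of dimension $2n>0$ which meets $M^s$. A \emph{cover} $Y'$ of $Y$ is a connected finite unramified cover $Y'^\circ\to Y^\circ$. We write $Y'_B$ and $Y'_{\Dol}$ for the normalizations of $Y$ in it, for the two algebraic structures. The metric, the functions $E$ and $h$, and the flows of $\nabla E$ and $\xi$ all lift to $Y'^\circ$. Let $f\colon Y'_{\Dol}\to B$ be the Stein factorization of $h$. Then $B$ is normal and affine.

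\begin{prop}\label{prop:fibration}
We have $\dim B=n$. Over a smooth dense Zariski open subset $B^\circ$, stable under both flows, the map $f$ is smooth and its fibers $A$ are Lagrangian abelian varieties contained in $Y'^\circ$. The image of $\pi_1(A)$ has finite index in $\pi_1(Y'^\circ)$.
\end{prop}

\begin{proof}
The Poisson bracket $\{h_i,h_j\}$ on $Y^\circ$ has weight $d_i+d_j-1$. By (M2) we have $E(t\cdot y)\leq t^2E(y)$ for $t\geq1$. By Lemma \ref{lem:estimates}, the bracket is then $O(t^{d_i+d_j-2})$ along each orbit. So it vanishes, and $\dim h(Y)\leq n$. Lemma \ref{lem:isotropic} gives the opposite inequality.

By (M4), the Hitchin image of any special subvariety has at most half its dimension. Hence $\dim h(Y\setminus Y^\circ)<n$, and the general fiber lies in $Y'^\circ$. It is smooth, projective and Lagrangian, so it is an abelian variety.

By Lemma \ref{lem:isotropic}, $Y'_{\Dol}$ has symplectic singularities. So it is klt with trivial canonical divisor \cite{Bea00}. The canonical bundle formula \cite{Amb04} then gives a klt pair $(B,\Delta)$ in which $\Delta$ dominates the discriminant divisor of $f$. Here the nef moduli part is absorbed into $\Delta$ by the usual perturbation, since it is big over the affine variety $B$.

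For each prime divisor $D\subseteq B\setminus B^\circ$, choose a prime divisor dominating it, and let $m_D$ be its multiplicity. The coefficient of $D$ in the discriminant is one minus a log canonical threshold, so it is at least $1-1/m_D$. The group $\pi_1(Y'^\circ)/\pi_1(A)$ is a quotient of $\pi_1(B^\circ)$ in which the $m_D$-th power of a meridian of $D$ is trivial. It is therefore a quotient of the orbifold fundamental group of $\big(B_{\reg},\sum(1-1/m_D)D\big)$.

The flow of $-\nabla E$ contracts $B$ to a point. So this last group is generated by the regional orbifold fundamental group at that point. For a klt pair, the regional group is finite by Braun's theorem \cite[Theorem 1]{Bra21}.
\end{proof}

\subsection{A Liouville theorem}
Over $B^\circ$, call a tangent vector \emph{vertical} if it is tangent to $A$, and \emph{horizontal} if it is orthogonal to $A$. Since $A$ is complex Lagrangian, $I$ preserves each type, while $J$ and $K$ exchange them. Hence, for a smooth function $p$ on $B^\circ$ and a horizontal vector $v$,
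\begin{equation}\label{eq:base}
\cQ(p\circ f)(v)=\text{the Levi form of $p$ evaluated on $df(v)$}.
\end{equation}

\begin{lemma}\label{lem:liouville}
Let $F$ be a nonzero $J$-holomorphic function on $Y'^\circ$. A smooth function $u$ on $\{F\neq0\}$ which is bounded above and satisfies $\cQ u\geq0$ is constant.
\end{lemma}

\begin{proof}
For $\epsilon>0$ put $u_\epsilon=u+\epsilon\log|F|$, and let $\bar u_\epsilon(b)$ be its maximum on $f^{-1}(b)$. Suppose that a smooth function $p$ touches $\bar u_\epsilon$ from above at $b$. Then $u_\epsilon-p\circ f$ has a local maximum at a point over $b$. There we have $\cQ(p\circ f)\geq\cQ u_\epsilon\geq0$. By \eqref{eq:base}, the Levi form of $p$ at $b$ is semipositive. This is the viscosity criterion for plurisubharmonicity, so $\bar u_\epsilon$ is plurisubharmonic.

Let $\epsilon\to0$. We find that the upper semicontinuous regularization of the fiberwise supremum of $u$ is plurisubharmonic. It is bounded above on the quasi-projective variety $B^\circ$, so it is constant. Now $u$ extends across $\{F=0\}$ as a subharmonic function. Since the fibers are compact, this extension attains its supremum, and so it is constant.
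\end{proof}

Let $\mathcal E$ be a bundle with a metric connection and a parallel orthogonal action of $I,J,K$. Assume that its curvature satisfies $R(Lv,Lw)=R(v,w)$ for $L=I,J,K$. This holds for the pullback of $TM^s$ by a quaternionic map, and for its parallel $\HH$-stable subbundles. A \emph{twistor section} of $\mathcal E$ is a section $s$ such that $\nabla s$ is $\HH$-linear. The velocity of a family of quaternionic maps is a twistor section.

Differentiate $\nabla_{Lv}s=L\nabla_vs$, and commute derivatives in the pairs $(v,Lv)$ and $(Iv,Jv)$. This gives
\begin{equation}\label{eq:second}
\nabla^2_{Lv,Lv}s=-\nabla^2_{v,v}s-L\,R(v,Lv)s,\qquad 2\nabla^2_{v,v}s=-\sum_{L=I,J,K}L\,R(v,Lv)s.
\end{equation}
So $\nabla^2s$ has trace zero on $\HH v$, and $\cQ|s|^2(v)=8|\nabla_vs|^2$. The vectors $L\nabla_vs$, for $L=1,I,J,K$, are orthogonal. Hence $\sum_L\big(d|s|^2(Lv)\big)^2\leq4|s|^2|\nabla_vs|^2$. It follows that
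\begin{equation}\label{eq:kato}
\cQ\Big(\frac{-1}{c+|s|^2}\Big)\geq0\qquad\text{for every constant }c\geq0,
\end{equation}
wherever the denominator is nonzero.

\begin{coroll}\label{cor:parallel}
With $F$ as in Lemma \ref{lem:liouville}, every twistor section on $\{F\neq0\}$ is parallel.
\end{coroll}

\begin{proof}
By \eqref{eq:kato} with $c=1$, the function $|s|^2$ is constant. Hence $8|\nabla_vs|^2=\cQ|s|^2(v)=0$.
\end{proof}

\subsection{Product decomposition}

\begin{theorem}\label{thm:product}
There is a cover $\hY$ of $Y$ with $\hY_B\simeq T\times Q$ and $Q=Q_1\times\dots\times Q_k$, where $T$ is an algebraic torus and each $(Q_i)_{\reg}$ is simply connected. It has the following properties.
\begin{enumerate}
\item The metric on $\hY^\circ$ is the product of an invariant flat metric on $T$ and of hyperk\"ahler metrics with irreducible holonomy on open subsets of the $Q_i$.
\item $E=\frac12|\ell|^2+E'$. Here $\ell$ is the quotient map of $T$ by its maximal compact subgroup, with values in a Euclidean space, and $E'$ is a function on $Q$.
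\item The group $\Lambda=\pi_1(\hY^\circ)=\pi_1(T)$ is generated by loops in a fiber $A$. Viewed in $\Lie T$, its elements are vertical vector fields.
\end{enumerate}
\end{theorem}

We call such a cover a \emph{product cover}. The properties persist when $T$ is replaced by an isogenous cover.

\begin{proof}
The class of an orbit of $S^1$ is central in $\pi_1(Y^\circ)$. Together with $\pi_1(A)$, it generates an abelian subgroup of finite index. Let $Y'$ be the corresponding cover. Then $\tau$ lifts to a map $Y'^\circ\times\CC^*\to Y'^\circ$. By Lemma \ref{lem:estimates}, every regular function $g$ on $Y'_B$ satisfies
\begin{equation}\label{eq:orderone}
\log|g(\tau(y,\lambda))|\leq c_{g,y}(|\lambda|+|\lambda|^{-1}).
\end{equation}

\smallskip\noindent\emph{Step 1: $H^1(Y'^\circ,\QQ)$ is spanned by the classes of units on $Y'_B$.}
By the residue sequence on a smooth compactification, it suffices to show that every Betti morphism $a$ from $Y'^\circ$ to an abelian variety is constant.

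For general $y$, the curve $a(\tau(y,\cdot))$ has homogeneous coordinates satisfying \eqref{eq:orderone}. By Jensen's formula, its area over $\rho^{-1}<|\lambda|<\rho$ is $O(\rho)$. An invariant one-form pulls back to a series $\sum c_k\lambda^k\,d\lambda/\lambda$. A nonzero $c_k$ with $k\neq0$ would contribute an area of order $\rho^{2|k|}$. So only $c_0$ occurs, and it is independent of $y$ because it is a period. Hence $a(\tau(y,-1))-a(y)$ is constant. But $\tau(\cdot,-1)$ is antiholomorphic for $J$, so $a$ is constant.

\smallskip\noindent\emph{Step 2: for a unit $g$, the form $d\log g$ is parallel.}
Apply \eqref{eq:orderone} to $g$ and $g^{-1}$. Locally in $y$, we get
\[g(\tau(y,\lambda))=\lambda^k\exp\big(a_{-1}(y)\lambda^{-1}+a_0(y)+a_1(y)\lambda\big).\]
Thus $a_{-1}+a_0\lambda+a_1\lambda^2$ is a holomorphic section of $\cO(2)$ on the twistor space of a small ball. Its Hamiltonian field, for the $\cO(2)$-valued symplectic form on the fibers, is a holomorphic vector field tangent to the fibers. As in \cite{HKLR87}, its real and imaginary parts for the real structure are induced by vector fields on the ball which preserve $I,J,K$.

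These fields do not depend on the branch of $a_0$. They are therefore global twistor sections of $TY'^\circ$, and are parallel by Corollary \ref{cor:parallel}. At $\lambda=1$ this says that the $\Omega_J$-dual of $d\log g$ is parallel.

\smallskip\noindent\emph{Step 3: there are no other parallel forms.}
This step applies to $Y'$ and to every further cover; they all have the same first Betti number $b$. Decompose the parallel $(1,0)$-forms for $I$ into weight spaces, on which the Lie derivative along $\xi$ acts by $iw$. The Poisson tensor is nondegenerate on these forms, and pairs weight $w$ with weight $1-w$.

A form $\alpha$ of weight $w\neq0$ is the differential of the holomorphic function $\alpha(\xi)/iw$, so it comes from $B$. Any two such forms pair to zero. Hence only the weights $0$ and $1$ occur, with the same multiplicity $l$.

The Hamiltonian fields of the weight one forms are vertical. So the weight zero forms restrict injectively to $A$, and their real parts inject into $H^1(Y'^\circ,\RR)$. This gives $2l\leq b$. Conversely, take units $g_1,\dots,g_b$ with independent classes. The real and imaginary parts of the $d\log g_j$ are $2b$ independent parallel forms, so $2b\leq4l$. Therefore $b=2l$, and these forms span all parallel forms.

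Let $\ff=\ff_0\oplus\ff_1$ be the corresponding orthogonal decomposition of the parallel vector fields. Then $\ff_1$ is horizontal, and it is spanned by the gradients of the $\log|g_j|$, whose differentials are exact. So $\ff_0=J\ff_1$ is vertical.

For a parallel form $\alpha$ of weight $w$, we have $d(\alpha(\nabla E))=w\alpha$. Thus $\Hess E$ is the identity on $\ff_1$ and zero on $\ff_0$. For $v\in\ff_0$ the function $dE(v)$ is constant, and it vanishes at a maximum of $E$ on $A$. After multiplying the $g_j$ by constants, we obtain $E=\frac12|\ell|^2+E'$. Here $\ell=(\log|g_j|)$, the norm is the one induced from $\ff_1$, and $E'$ is annihilated by $\ff$.

\smallskip\noindent\emph{Step 4: the torus factor.}
The fields in $\ff$ extend to holomorphic vector fields on the normal variety $Y'_B$. Their flows preserve $E'$ and translate $\ell$. Since $E$ is proper, the flows are complete.

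The flows of $\ff_0$ preserve $E$. So they act on each $\cO_c(Y'_B)$, and they preserve the supremum norm on a large sublevel set of $E$. Take $c$ so large that this space generates the coordinate ring. The closure of these flows is then a compact torus of algebraic automorphisms preserving $E$ and $\Omega_J$. By \eqref{eq:potential}, its Lie algebra consists of fields preserving $I,J,K$. These are parallel and preserve $E$, so the Lie algebra is $\ff_0$.

The complexified torus $T$ acts on $Y'_B$, and $\Lie T=\ff$. The map $(g_j)\colon Y'_B\to(\CC^*)^b$ is equivariant for an isogeny $T\to(\CC^*)^b$. If $Q$ is a connected component of the fiber over $1$, then $T\times Q\to Y'_B$ is finite \'etale.

The group $\pi_1(Q_{\reg})$ is finitely generated abelian of rank zero. Replace $Q$ by its normalization in the universal cover of $Q_{\reg}$. By Proposition \ref{prop:fibration}, an isogeny of $T$ then gives (3). By Step 3, the metric on $Q$ has no flat factor.

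\smallskip\noindent\emph{Step 5: the remaining factors.}
Fix a general $t\in T$, and put $Q^\circ=\{q\mid(t,q)\in\hY^\circ\}$. Its complement has codimension at least $2$, so it is simply connected. By de Rham's theorem, $TQ^\circ$ is a sum of $k$ parallel subbundles, which are pairwise nonisomorphic irreducible representations of the holonomy group. They are $\HH$-stable.

Near a point $q_0$ we have local product coordinates. Let $\mu(q^1,\dots,q^k)$ be the point whose $i$-th coordinate is that of $q^i$. By Lemma \ref{lem:extension}, the composite of this germ with the map to $M$ extends to $(Q^\circ)^k$, and it takes values in $Y^\circ$ outside a subset of codimension at least $2$. It therefore lifts to $\hY^\circ$ there. By normality, $\mu$ extends to a holomorphic map $Q^k\to Q$.

The derivative of the Killing field $\xi$ normalizes the holonomy algebra, so it preserves each of the $k$ subbundles. Hence $E'$ is locally a sum of functions of the separate coordinates. The sum of $E'\circ\mu$ over the cyclic permutations of the arguments thus equals $\sum_iE'(q^i)$. This holds near the base point, and so everywhere. Since $E'\geq0$, Lemma \ref{lem:estimates} shows that $\mu$ has polynomial growth. So $\mu$ is algebraic.

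Put $p_i(q)=\mu(q_0,\dots,q,\dots,q_0)$, with $q$ in position $i$. The identities
\[p_i\circ p_i=p_i,\qquad \mu(p_1(q),\dots,p_k(q))=q,\qquad p_i(\mu(q^1,\dots,q^k))=p_i(q^i)\]
hold near $q_0$, and hence everywhere. Let $Q_i$ be the fixed locus of $p_i$. Then $(p_i)\colon Q\to\prod Q_i$ is an isomorphism with inverse $\mu$.
\end{proof}

\begin{definition}\label{def:split}
Let $Y\subseteq Z$ be special subvarieties meeting $M^s$. We say that $Y$ is \emph{split} in $Z$ if it meets $Z^\circ$ and $T_yY$ is invariant under the restricted holonomy group of $Z^\circ$, for some $y\in Y^\circ\cap Z^\circ$. As $Y^\circ$ is totally geodesic, this then holds for every such $y$.
\end{definition}

\begin{coroll}\label{cor:split}
Let $T\times\prod Q_i\to Z$ be a product cover. A split subvariety of $Z$ is the image of $S\times\prod_{i\in\cI}Q_i\times\{p\}$, for a translated subtorus $S$, a subset $\cI$ and a point $p$.
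\end{coroll}

\begin{proof}
An invariant subspace is the sum of a subspace of $\Lie T$ and of the tangent spaces of some of the $Q_i$. A totally geodesic submanifold is locally determined by one tangent space. So a component of the preimage has the stated form, where $S\subseteq T$ is an irreducible algebraic subvariety which is locally a coset of an analytic subgroup. Such a subvariety is a translated subtorus.
\end{proof}

\section{Families of quaternionic maps}\label{sec:families}

Let $Y\subseteq Z$ be special subvarieties meeting $M^s$, with $\dim Y=2n>0$. Let $\hY$ be a product cover of $Y$. Denote by
\[P=P(\hY,Z)\]
the set of isometric quaternionic maps $\psi\colon\hY^\circ\to M$ with image in $Z$. We do not require them to commute with the circle action.

\subsection{The space of maps}

\begin{lemma}\label{lem:P}
Let $\psi\in P$.
\begin{enumerate}
\item The function $E\circ\psi-E$ is an affine function of $\ell$. For every parallel normal field $s$ along $\psi$, the function $\langle\nabla E,s\rangle$ is constant.
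\item The map $\psi$ extends to a finite morphism $\hY_B\to Z$. Its coordinates lie in $\cO_c(\hY_B)$, with $c$ independent of $\psi$.
\end{enumerate}
In the vector space $\mathbb A=\cO_c(\hY_B)^N$, the set $P$ is subanalytic, and it is real analytic near each of its points. Both $T$ and the flow of $\xi$ act on it real analytically.
\end{lemma}

\begin{proof}
By (M2), the field $\xi\circ\psi-d\psi(\xi)$ is a twistor section. So it is parallel, and the same is true of $\nabla E\circ\psi-d\psi(\nabla E)$. The tangential part of the latter is the gradient of $E\circ\psi-E$. This function is therefore affine on $\Lie T$ and single valued. Pairing the same field with $s$ gives the rest of (1).

It follows that $E\circ\psi$ is proper and at most $2E+c_\psi$. Normality and Lemma \ref{lem:estimates} now give (2).

By \eqref{eq:potential}, $P$ consists of the morphisms $\psi\in\mathbb A$ which map into $Z$, meet $M^s$, satisfy $\psi^*\Omega_J=\Omega_J$, and for which $E\circ\psi-E$ is affine in $\ell$. The first three conditions define a locally closed algebraic set. The last can be tested on any small ball in $\hY^\circ$. It is subanalytic by Lemma \ref{lem:tame}(2). It is real analytic near $\psi$, as we see by choosing a ball which $\psi$ maps into $M^s$.

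The torus acts by precomposition, and the flow of $\xi$ acts by conjugation. These actions are real analytic because an element of $\mathbb A$ is determined linearly by its values at finitely many general points.
\end{proof}

\subsection{Complexification}

\begin{prop}\label{prop:hartogs}
Let $\psi_t$ be a germ of a real analytic arc in $P$. Then its holomorphic extension to small complex $t$ also lies in $P$.
\end{prop}

\begin{proof}
The velocity $\partial_t\psi_t$ is parallel by Corollary \ref{cor:parallel}, so its tangential part lies in $\Lie T$. We may precompose with an analytic arc of translations, since their complexifications also preserve $P$. In this way we arrange that the velocity is normal and that $E\circ\psi_0-E$ is constant. Put
\[\Psi(t,y)=\psi_t(y),\qquad u(t,y)=E(\Psi(t,y))-E(y).\]
By Lemma \ref{lem:P}(1), $u(t,\cdot)$ is constant for every real $t$.

Extend $\Psi$ holomorphically to $t$ in a neighborhood of a small closed disc $D$. It still takes values in $Z$. The form $\Psi^*\Omega_J$ equals the pullback of $\Omega_J$ from $\hY$ when $t$ is real, because the velocity is normal. By holomorphy, this holds for all $t$. Choose a regular function $F$ on $M_B$ which vanishes on $M\setminus M^s$ but not on the image of any $\psi_t$, shrinking $D$ if necessary.

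Give $D\times\hY^\circ$ the product complex structure $(i,J)$, and use $\cL$ for its Levi form. Let $a$ be tangent to $D$ and $v$ tangent to $\hY^\circ$. The form $\Omega_J$ takes the value $i|v|^2$ on the pair $d\Psi(a,v)$, $d\Psi(0,Iv)$. Also $|\Omega_J(w,w')|\leq|w||w'|$. By \eqref{eq:potential}, on $\{F\circ\Psi\neq0\}$ we therefore have
\begin{equation}\label{eq:key}
\cL u(a,v)+\cL u(0,Iv)=|d\Psi(a,v)|^2+|d\Psi(0,Iv)|^2-2|v|^2\geq0 .
\end{equation}
If equality holds for $a=0$ and all $v$, then $d\psi_t$ is isometric and commutes with $I$.

Let $c$ be the maximum of $u$ on the compact set where $t\in D$ and all $|h_j(y)|\leq1$.

\begin{claim}
We have $u\leq c$ everywhere.
\end{claim}

\begin{claimproof}
Write $e^z\cdot b$, for $z\in\CC$, for the action of the two flows on $B$. We may assume that $B^\circ$ does not contain the fixed point. By continuity, it suffices to consider a point $(t_1,y_1)$ with $f(y_1)\in B^\circ$, with $F(\Psi(t_1,y_1))\neq0$, and with $t_1$ in the interior of one of the two half discs $D^\pm$.

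Write $f(y_1)=e^{s}\cdot b$, where $s>0$ and all $|h_j(b)|\leq1$. Choose a continuous function $H$ on $D^\pm$ which is harmonic in the interior, vanishes on the semicircle, and satisfies $H(t_1)=s$. The set
\[\mathcal N=\{(t,y)\mid t\in D^\pm,\ f(y)\in e^{H(t)+i\RR}\cdot b\}\]
is compact and contains $(t_1,y_1)$. Over the semicircle, $u\leq c$ on $\mathcal N$ by the definition of $c$. Over the diameter, $u\leq c$ because $u(t,\cdot)$ is constant. So it is enough to show, for every $\epsilon>0$, that
\[u_\epsilon=u+\epsilon\big(|t|^2+\log|F\circ\Psi|\big)\]
does not attain its maximum on $\mathcal N$ over an interior point.

Suppose that it does so at $(t,y)$. Choose holomorphic coordinates $z_1,\dots,z_n$ near $f(y)$ in which the action is translation in $z_1$. After adding constants to them, $\mathcal N$ contains the local submanifold through $(t,y)$ given by
\[\re z_1=H(t),\qquad z_2=\dots=z_n=0.\]
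By Lagrange's rule, there is a real linear combination $p$ of these real equations such that $u_\epsilon-p$ has a critical point at $(t,y)$. Its Hessian there is seminegative on the tangent space of the submanifold.

Choose $a\neq0$ with $dH(ia)=0$. Let $v$ be the horizontal vector with $dz_1(v)=dH(a)$ and $dz_j(v)=0$ for $j>1$. The four vectors
\[(a,v),\qquad(ia,Jv),\qquad(0,Iv),\qquad(0,JIv)\]
are tangent to the submanifold. Indeed, $Jv$ and $JIv$ are vertical, and $dz_1(Iv)$ is purely imaginary. Hence
\[\cL(u_\epsilon-p)(a,v)+\cL(u_\epsilon-p)(0,Iv)\leq0.\]
The function $p$ contributes zero to this sum, since it is a harmonic function of $t$ plus the real part of an $I$-holomorphic function of $y$. The function $u_\epsilon$ contributes a positive amount, by \eqref{eq:key} and because $a\neq0$. This is a contradiction.
\end{claimproof}

For each $t$, the function $u(t,\cdot)$ is now bounded above, and $\cQ u(t,\cdot)\geq0$ by \eqref{eq:key}. It is constant by Lemma \ref{lem:liouville}. So equality holds in \eqref{eq:key} for $a=0$, and $\psi_t\in P$.
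\end{proof}

\begin{coroll}\label{cor:complex}
The set $P$ is a complex analytic space. A bounded subset of $\mathbb A$ meets only finitely many of its irreducible components. Each component is subanalytic, and is stable under $T$ and under the flow of $\xi$.
\end{coroll}

\begin{proof}
In a small polydisc $U$ around a point of $P$, we can write $P=\{\rho(z,\bar z)=0\}$, with $\rho$ holomorphic on $U\times\bar U$ and Hermitian symmetric. The manifold points of $P\cap U$ are dense and form finitely many connected manifolds. Each such manifold $V$ is complex by Proposition \ref{prop:hartogs}, so $\rho$ vanishes on $V\times\bar V$. Following Diederich--Forn\ae ss \cite{DF78}, put
\[V'=\{w\in U\mid\rho(z,\bar w)=0\ \text{for all }z\in V\},\qquad V''=\{z\in V'\mid\rho(z,\bar w)=0\ \text{for all }w\in V'\}.\]
Then $V''$ is a closed complex analytic subset of $U$, and $V\subseteq V''\subseteq P$. So $P\cap U$ is a finite union of complex analytic sets.

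The irreducible components of $P$ are the closures in $P$ of the connected components of its manifold locus. The other assertions therefore follow from Lemma \ref{lem:P}.
\end{proof}

\subsection{Maximal nonsplit subvarieties do not deform}

\begin{prop}\label{prop:rigid}
Let $Y_1$ be maximal among the special subvarieties of $Z$ which meet $M^s$ and are not split in $Z$. Assume that $Y_1$ meets $Z^\circ$. If an irreducible component $P_1$ of $P$ contains a map $\psi_1$ with $\psi_1(\hY_B)=Y_1$, then every map in $P_1$ has image $Y_1$.
\end{prop}

\begin{proof}
Let $W$ be the closure in $M$ of the union of the images of the maps in $P_1$. We first show that $W$ is special. Since $P_1$ is $T$-stable, that union is the image of
\[\mathrm{ev}\colon Q\times P_1\to M_B,\qquad(q,\psi)\mapsto\psi(1,q).\]

Write $E\circ\psi=E'+\frac12|\ell|^2+\langle a,\ell\rangle+c$. This function is nonnegative, so $\frac12|a|^2\leq\min E'+c$. A bound on $E(\psi(1,q))=E'(q)+c$ therefore bounds $q$, $c$ and $a$. It then bounds $\psi$ in $\mathbb A$. A limit of maps in $P$ lies in $P$ if its image meets $M^s$. Hence $\mathrm{ev}$ is proper over $M^s$, and its image is subanalytic in $\CC^N$.

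By Remmert's theorem, $W\cap M^s$ is an irreducible analytic set. Being subanalytic, it has locally finite volume in $\CC^N$. By Bishop's theorem, $W$ is analytic. It is $S^1$-stable by Corollary \ref{cor:complex}, so it is special by Proposition \ref{prop:algebraic}.

Suppose that some map in $P_1$ has an image different from $Y_1$. All images are irreducible of the same dimension, so $Y_1\subsetneq W\subseteq Z$. By maximality, $W$ is split in $Z$.

The tangent vectors of $(P_1)_{\reg}$ are parallel fields along the corresponding maps, by Corollary \ref{cor:parallel}. So the subbundle $d\psi(T\hY^\circ)$ is parallel along the evaluation map on $\hY^\circ\times(P_1)_{\reg}$, in the directions of both factors. At a general point $(y,\psi)$, evaluation is a submersion to $W^\circ\cap Z^\circ$. Hence $d\psi(T_y\hY^\circ)$ extends locally to a parallel subbundle of $TW^\circ$. As $W^\circ$ is locally a Riemannian factor of $Z^\circ$, it also extends to a parallel subbundle of $TZ^\circ$.

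The metric is analytic, so this subspace is invariant under the restricted holonomy group of $Z^\circ$. That is a closed condition. Letting $\psi$ tend to $\psi_1$, we find that $Y_1$ is split, which is a contradiction.
\end{proof}

\section{Finiteness}\label{sec:finite}

Most of this section is devoted to the following proposition.

\begin{prop}\label{prop:deform}
Let $Z$ be a special subvariety. Let $\cY$ be an infinite set of special subvarieties of $Z$ which meet $M^s$ and have the same dimension $2n>0$. Then there is a product cover $\hY$ of a member of $\cY$ with the following property. Some irreducible component of $P(\hY,Z)$ contains a map whose image belongs to $\cY$, and also a map with a different image.
\end{prop}

\subsection{A foliation by hyperk\"ahler submanifolds}
For $Y\in\cY$, let $\Fr_Y\subseteq\Fr$ be the set of frames $e$ over $Y^\circ$ with $e(\HH^n)=TY$. This is a connected analytic manifold with the same fundamental group as $Y^\circ$. Its tangent bundle is spanned by the $X_u$, for $u\in\HH^n$, and by $\mathfrak{sp}(n)\oplus\mathfrak{sp}(m-n)$. Call these the \emph{leaf fields}.

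Fix $R$ larger than the maximum of $E$ on $h^{-1}(0)$. Then every $Y^\circ$ meets $\{E<R\}$. So an element of $\cR$ which vanishes on $\Fr_Y\cap\{E\leq R\}$ vanishes on $\Fr_Y$. By Lemma \ref{lem:tame}(1), we may replace $\cY$ by an infinite subset for which the zero set in $\{E\leq R\}$ of the ideal
\[\pp=\{F\in\cR\mid F\text{ vanishes on every }\Fr_Y\}\]
is minimal. We then have the following principle, which persists when members of $\cY$ are discarded.
\begin{equation}\label{eq:dense}
\text{An element of $\cR$ which vanishes on infinitely many $\Fr_Y$ lies in $\pp$.}
\end{equation}

Let $\nu$ be the largest dimension of the span of the $dF$, for $F\in\pp$, at a point of some $\Fr_Y$. All the corresponding minors of size $\nu+1$ lie in $\pp$. Let $\cV$ be the part of the zero set of $\pp$ where this dimension equals $\nu$.

\begin{lemma}\label{lem:foliation}
The set $\cV$ is an analytic submanifold of $\Fr$, whose tangent bundle is locally spanned by fields with coefficients in $\cR$. It contains all but finitely many $\Fr_Y$, and one of its connected components contains infinitely many.

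The leaf fields define a foliation of $\cV$. Its plaques project to hyperk\"ahler submanifolds of $M^s$ which lie in $Z$, are tangent to $\nabla E$, and on which $h$ has rank at most $n$.
\end{lemma}

\begin{proof}
Let $F_1,\dots,F_\nu\in\pp$ have independent differentials at a point of $\cV$. Cramer's rule gives fields with coefficients in $\cR$ which annihilate the $F_i$ and span the kernel of their differentials near that point. The derivative of an element of $\pp$ along such a field is a minor of size $\nu+1$, so it lies in $\pp$ again. By analyticity, $\pp$ vanishes on the local manifold $\{F_1=\dots=F_\nu=0\}$. This proves the first sentence.

The leaf fields preserve $\pp$. By Taylor expansion, their flows preserve its zero set and the span of its differentials there. So they preserve $\cV$, and each $\Fr_Y$ which meets $\cV$ is contained in it. By \eqref{eq:dense}, all but finitely many do. By Lemma \ref{lem:tame}(1), only finitely many components of $\cV$ meet $\{E\leq R\}$.

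Involutivity, and each of the listed properties, is expressed by elements of $\cR$ which vanish on every $\Fr_Y$.
\end{proof}

From now on, assume that all $\Fr_Y$ lie in one component of $\cV$. We identify a plaque with its projection to $M^s$.

An arc of plaques has a normal velocity field $s$. Flowing along it gives maps between the plaques, which we call the \emph{normal flow}. These maps preserve the metric and the three K\"ahler forms, because the plaques are totally geodesic with $\HH$-stable tangent spaces. So they are isometric and quaternionic, and $s$ is a twistor section of the normal bundle. They also preserve $E$, because $\nabla E$ is tangent to the plaques.

We call these fields $s$ the \emph{Jacobi fields} of the foliation. In the parallelism of $\Fr$, the components of a tangent vector to $\cV$ modulo the leaf fields are the values of $s$ and $\nabla s$ at the base point. Thus the tangent space of a transversal is identified with a space of germs of Jacobi fields. The holonomy of the foliation acts on it by analytic continuation.

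\subsection{Jacobi fields along a special subvariety}
Let $Y\in\cY$, and let $\hY$ be a product cover with lattice $\Lambda\subset\Lie T$. The Jacobi fields along $Y$ form a finite-dimensional $\Lambda$-stable space $\cJ$ of twistor sections on the universal cover $\widetilde Y$ of $Y^\circ$.

\begin{lemma}\label{lem:jacobi}
Every $s\in\cJ$ is an affine function on $\Lie T$, with values in the space of parallel normal fields on $\widetilde Y$. The unipotent part of the action of $\gamma\in\Lambda$ on $\cJ$ is $s\mapsto s+\nabla_\gamma s$. If $\nabla_\gamma s=0$ for all $\gamma\in\Lambda$, then $s$ is parallel.
\end{lemma}

\begin{proof}
Split the normal bundle on $\widetilde Y$ orthogonally as $\mathcal E_0\oplus\mathcal E_1$, where $\mathcal E_0$ is spanned by the parallel sections. Suppose that the projection of $\cJ$ to $\mathcal E_1$ is nonzero. As $\Lambda$ is abelian, the complexification of this projection contains a common eigenvector $s$.

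Choose a linear function $a$ on $\Lie T$, with gradient in $\Lambda\otimes\RR$, such that
\[G=-e^{-a}|s|^{-2}\]
descends to $\hY^\circ$. We give $G$ the value $-\infty$ at the zeros of $s$. By Theorem \ref{thm:product}(3), $da$ vanishes on horizontal vectors.

Consider a local maximum of $G-p\circ f$, with $p$ smooth on $B^\circ$. There $dG$ vanishes on vertical vectors. So the cross terms in $\cQ(e^aG)(v)$ vanish for horizontal $v$, and \eqref{eq:kato} gives
\begin{equation}\label{eq:twisted}
\cQ G(v)\geq|G|\,\big(da(Jv)^2+da(Kv)^2\big)\geq0 .
\end{equation}
As in Lemma \ref{lem:liouville}, the fiberwise maximum of $G$ is plurisubharmonic. It is negative, so it is constant, and $G$ attains its supremum. At such a point \eqref{eq:twisted} gives $da=0$.

Thus $|s|^2$ descends to $\hY^\circ$, and the proof of Corollary \ref{cor:parallel} shows that $s$ is parallel. This contradicts the definition of $\mathcal E_1$.

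So $\cJ$ consists of sections of the flat bundle $\mathcal E_0$, and $\nabla^2s=0$ by \eqref{eq:second}. The parallel one-forms on $\widetilde Y$ come from $T$, which gives the first assertion. An element $\gamma$ acts on affine functions by a translation of the argument, composed with a commuting orthogonal transformation of the values. This gives the second assertion. The third holds because $\nabla s$ is $\HH$-linear and $\Lambda$ spans $\Lie T$ over $\HH$.
\end{proof}

\subsection{The case of a nonparallel Jacobi field}
We prove Proposition \ref{prop:deform} under the assumption that some Jacobi field of the foliation is not parallel. By Lemma \ref{lem:foliation} and \eqref{eq:dense}, there is then such a field along all but finitely many $Y\in\cY$. The idea is to restrict attention to plaques with the same Hitchin image.

After shrinking $\cY$, choose a tuple $h'$ of $n$ Hitchin coordinates which are independent on every $Y$. Let $\delta\in\cR$ be the Gram determinant of $dh'$ along the plaques. Near a point $y$ of a plaque where $\delta\neq0$, we have $h=\beta\circ h'$ on the plaque, for a holomorphic germ $\beta$.

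Let $\kappa=(\kappa_1,\kappa_2,\dots)$ consist of the real and imaginary parts of $h'(y)$ and of the Taylor coefficients of $\beta$ at $h'(y)$. These are functions on $\cV\cap\{\delta\neq0\}$, and they lie in $\cR[1/\delta]$. Let $\cV'$ be the open subset where $\kappa$ has maximal rank. By \eqref{eq:dense}, it meets all but finitely many $\Fr_Y$. The level sets of $\kappa$ in $\cV'$ are manifolds. By Cramer's rule again, their tangent spaces are locally spanned by fields with coefficients in $\cR$.

Take a frame $e\in\Fr_Y\cap\cV'$ over a point $y$ which comes from a smooth fiber $A$ of $\hY$. Let $D$ be a transversal through $e$ on which $h'$ is constant, and let $D_0\subseteq D$ be the level set of $\kappa$ through $e$. Then $D_0$ is a submanifold, and it parametrizes the nearby plaques with the same germ $\beta$ as $Y$.

The group $\Lambda$ is generated by loops in $A$. Along these loops $\delta\neq0$, and on each nearby plaque $\kappa$ is constant on the level sets of $h'$. So the holonomy of $\Lambda$ preserves each function $\kappa_i$ on $D$. It therefore preserves $D_0$ and acts trivially on $T_eD/T_eD_0$. By Lemma \ref{lem:jacobi},
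\begin{equation}\label{eq:shear}
\nabla_\gamma(T_eD)\subseteq T_eD_0\qquad\text{for all }\gamma\in\Lambda.
\end{equation}

\begin{claim}
The Jacobi fields tangent to $D_0$ are parallel, at every point of $D_0$ near $e$.
\end{claim}

\begin{claimproof}
We first work at $e$. Let $y'\in Y$ be near $y$. The loci $\{h'=h'(y')\}$ in the plaques of $D_0$ form a family which maps into a single fiber of $h$. By Lemma \ref{lem:isotropic}, the image of its tangent space at $y'$ is $\Omega_I$-isotropic.

This image contains the vertical space of $Y$. For each $s\in T_eD_0$, it also contains $s(y')+v$ for some $v\in T_{y'}Y$. As $s$ is normal and the vertical space is Lagrangian in $T_{y'}Y$, isotropy forces $v$ to be vertical. So the image contains $s(y')$ itself. Hence $\Omega_I(s,s')$ vanishes identically for all $s,s'\in T_eD_0$.

By \eqref{eq:shear}, we may take $s'=\nabla_\gamma s$, which is parallel. Differentiating in the direction $J\gamma$ gives $\Omega_I(Js',s')=0$, so $s'=0$. By Lemma \ref{lem:jacobi}, $s$ is parallel.

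This holds at a general point of $\Fr_Y$, for every $Y$ such that $\Fr_Y$ meets $\cV'$. Apply \eqref{eq:dense} to the components $\nabla s$ of the Cramer fields tangent to the level sets of $\kappa$. We find that these components vanish on all of $\cV'$.
\end{claimproof}

The lengths of these parallel fields define an analytic Riemannian metric on $D_0$, and $\Lambda$ acts on $D_0$ by isometries fixing $e$.

Now choose $Y$ such that $T_eD$ contains a nonparallel field $s$, and choose $\gamma$ with $w=\nabla_\gamma s\neq0$. Then $w\in T_eD_0$ by \eqref{eq:shear}. The operator $\nabla_\gamma$ commutes with $\Lambda$, and by the claim it factors through the trivial representation $T_eD/T_eD_0$. So $w$ is fixed by $\Lambda$. Therefore $\Lambda$ fixes every point near $e$ of the geodesic of $D_0$ tangent to $w$.

The normal flow along this geodesic gives germs of isometric quaternionic maps $\psi_t$. By Lemma \ref{lem:extension}, they extend to $\widetilde Y$. For $\gamma\in\Lambda$, the family $\psi_t\circ\gamma$ is the normal flow along the holonomy image of the geodesic, which is the same geodesic. So the $\psi_t$ descend to $\hY^\circ$.

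They form an arc in $P(\hY,Z)$, which passes through the covering map of $Y$ with nonzero normal velocity. The components of $P(\hY,Z)$ are locally finite. So one of them contains both $\psi_0$ and some $\psi_t$ with a different image. This proves Proposition \ref{prop:deform} in the first case.

\subsection{The case where all Jacobi fields are parallel}
In this case their lengths define analytic Riemannian metrics on the transversals, and holonomy maps are isometries.

The normal flows are also locally independent of the path. Indeed, let $s,s'$ be normal fields lifted from a transversal, and let $v$ be tangent to the plaques. Then
\[\langle\nabla_ss',v\rangle=-\langle s',\nabla_sv\rangle=-\langle s',\nabla_vs\rangle=0,\]
so $[s,s']$ is normal. We can thus cover $\cV$ by flow boxes in which all plaques are identified, by the normal flow, with one simply connected hyperk\"ahler manifold.

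Fix $Y\in\cY$, a product cover $\hY$, a frame $e\in\Fr_Y$ and a transversal $D$ through $e$. The closure of the holonomy of $\Lambda$ is a compact abelian group $G$ of isometries of a ball in $D$ about $e$. After an isogeny of $T$, we may assume that $G$ is connected.

For $d\in D$, the normal flow from $e$ to $d$ extends to an isometric quaternionic map $\psi_d\colon\widetilde Y\to M$. We have $E\circ\psi_d=E$, and for $d$ near $e$,
\begin{equation}\label{eq:equivariance}
\psi_d\circ\gamma=\psi_{\gamma\cdot d}\qquad(\gamma\in\Lambda).
\end{equation}

\begin{claim}
Every $Y_1\in\cY$ is the image of a map $\psi\in P(\hY,Z)$ with $E\circ\psi=E$.
\end{claim}

\begin{claimproof}
Join $e$ to a frame of $Y_1$ by a path in $\cV$, and cover the path by a chain of flow boxes. Their transversals glue along the path. Let $d_1$ be its endpoint in the last transversal.

We first continue the family $\psi_d$ along this chain. Suppose that, in one box, it is obtained by identifying an open subset of $\widetilde Y$ with an open subset of the common plaque. Compose the inverse identification with $\widetilde Y\to Y$. By Lemma \ref{lem:extension}, this map extends to the whole plaque, and it takes values in $Y^\circ$ outside a proper analytic subset. The complement of that subset is connected. Along a path in it, we can continue the identification to a point in the overlap with the next box. There Lemma \ref{lem:extension} defines $\psi_d$ again, compatibly with the previous box.

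The map $(d,y)\mapsto\psi_d(y)$ is real analytic near every point where its value lies in $M^s$. To see this, note that $\psi_d$ is totally geodesic. So $\psi_d(y)$ is the endpoint of a broken geodesic whose initial data depend analytically on $d$.

The Killing fields given by $\Lie G$ also continue along the chain, since the metric is analytic \cite{Nom60}. If $\eta\in\Lie G$ is small enough, then $\exp\eta$ is defined along the whole path. Suppose that $\gamma\in\Lambda$ acts on $D$ as $\exp\eta$. Then \eqref{eq:equivariance} continues analytically to
\[\psi_{d_1}\circ\gamma=\psi_{(\exp\eta)d_1}.\]

The image of the left side lies in $Y_1$. So the plaque of $(\exp\eta)d_1$ lies in $Y_1$. For small $\eta$, it is close to the plaque of $d_1$, which is an open subset of the embedded manifold $Y_1^\circ$. Hence $(\exp\eta)d_1=d_1$, and $\psi_{d_1}\circ\gamma=\psi_{d_1}$.

The image of $\Lambda$ is dense in the connected group $G$. So the elements $\gamma$ whose images lie in a given neighborhood of the identity generate $\Lambda$. Thus $\psi_{d_1}$ descends to $\hY^\circ$. By Lemma \ref{lem:P}(2), its extension to $\hY_B$ has image $Y_1$.
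\end{claimproof}

The maps with $E\circ\psi=E$ form a bounded subset of $\mathbb A$. By Corollary \ref{cor:complex}, they lie in finitely many components of $P(\hY,Z)$. As $\cY$ is infinite, one component contains maps onto two different members of $\cY$. This completes the proof of Proposition \ref{prop:deform}. \qed

\subsection{Proofs of the main results}

\begin{theorem}\label{thm:finite}
Let $Z\subseteq M$ be a special subvariety meeting $M^s$. Among the special subvarieties of $Z$ which meet $M^s$ and are not split in $Z$, only finitely many are maximal.
\end{theorem}

\begin{proof}
A maximal one which does not meet $Z^\circ$ is a component of $Z\setminus Z^\circ$. The others have positive dimension. If there were infinitely many of them, then infinitely many would have the same dimension. Proposition \ref{prop:deform} would then contradict Proposition \ref{prop:rigid}.
\end{proof}

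\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose a smooth complete intersection curve $C\subset X\times\mathbb P^2$ of genus at least $2$. The map $\pi_1(C)\to\pi_1(X)$ is surjective. So $M_B(X,r)$ is a closed subvariety of $M_B(C,r)$, and the inclusion commutes with the action of $\CC^*$.

By (M4), every special subvariety of $M_B(X,r)$ equals $\sigma(Y)$, where $\sigma\colon M\to M_B(C,r)$ is one of finitely many direct sum maps and $Y\subseteq M$ is special and meets $M^s$. The variety $Y$ lies in one of the finitely many components of $\sigma^{-1}(M_B(X,r))$, and these are special.

Apply Theorem \ref{thm:finite} to the components which meet $M^s$, then to their maximal nonsplit subvarieties, and so on. The dimension drops at each stage. We obtain finitely many special subvarieties $Z_j$ such that every $Y$ as above is split in one of them. Let $\Phi_j$ be the composite of a product cover of $Z_j$ with $\sigma$; if $Z_j$ is a point, take the trivial product. Theorem \ref{thm:product} gives (1), and Corollary \ref{cor:split} gives (2).
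\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:jump}]
By semicontinuity, a twisted jump locus is the image of a closed invariant subset of the representation variety, so it is closed. Scaling the Higgs field of $\mathbb V$ scales that of $\mathbb F\otimes g^*\varrho(\mathbb V)$, because $\mathbb F$ is a fixed point. Cohomology is computed by the Dolbeault complex \cite[\S2]{Sim92}, whose isomorphism class is unchanged by scaling. So the locus is $S^1$-stable, and its components are special by Proposition \ref{prop:algebraic}.

Write a component as $Z=\sigma(Y)$, with $Y$ split in $Z_j$. Let $Q$ be the product of the factors which occur in Corollary \ref{cor:split}. The finite map $S\times Q\to Y^\nu$ is \'etale over $Y^\circ\cap Z_j^\circ$, whose complement has codimension at least $2$. Choose an isogeny $T\to S$ such that $\pi_1(T)$ is a characteristic subgroup of $\pi_1((Y^\nu)_{\reg})$. Then $T\times Q\to Y^\nu$ is Galois, and every automorphism of $Y^\nu$ lifts to it.

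On $M^s$, the fibers of $\sigma$ are the orbits of the group which permutes factors of equal rank. So $Z^\nu$ is the quotient of $Y^\nu$ by the stabilizer of $Y$ in this group. The lifts of the elements of this stabilizer form the required group $H$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:AO}]
There are only finitely many pairs $(j,\cI)$. So for one of them we have $W=\Phi_j(\widetilde W)$, where $\widetilde W$ is irreducible and contains a dense union of positive-dimensional sets $S\times\prod_{i\in\cI}Q_{j,i}\times\{p\}$. If $\cI$ is nonempty, take $F=Q_{j,i}$ for some $i\in\cI$.

Otherwise, write finitely many equations for $\widetilde W$ as sums over characters of $T_j$. A set $S\times\{p\}$ lies in $\widetilde W$ exactly when certain partial sums vanish at one of its points. These partial sums run over the characters with a given restriction to the subtorus underlying $S$. Only finitely many partitions of the characters can occur. So each $S$ can be enlarged, inside $\widetilde W$, to a coset of one of finitely many positive-dimensional subtori. By density, one of these subtori stabilizes $\widetilde W$, and we take it as $F$.
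\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:curve}]
Let $Z=M_B(C,\SL_r)$, so that $Z^\circ$ is the irreducible locus. It contains the cotangent bundle of the moduli space of stable bundles with trivial determinant, and the complement has codimension at least $2$ \cite{Fal93}. That moduli space is simply connected with second Betti number one \cite{DU95}. So the same is true of $Z^\circ$. By Theorem \ref{thm:product}, $Z^\nu=Q_1\times\dots\times Q_k$, with no torus factor.

The form $\omega_I$ of a factor $Q_i$ is not exact. If it were, its pullback would be exact and semipositive on a compact fiber $A$, so it would vanish there. Then $TA$ and $J(TA)$ would both be orthogonal to $TQ_i$, although together they span $TZ^\circ$.

By the K\"unneth formula, we get $k=1$. Hence no proper positive-dimensional special subvariety is split in $Z$. By Theorem \ref{thm:finite}, they all lie in finitely many proper special subvarieties, where we include the components of the reducible locus.

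Finally, suppose that a twisted Betti number at $\mathbb V$ exceeds its generic value. Then $\mathbb V$ lies in a proper special subvariety of $Z$. Either that subvariety has positive dimension, or $\mathbb V$ is fixed by $S^1$ and so underlies a variation of Hodge structure \cite[\S4]{Sim92}.
\end{proof}

\end{document}
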